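\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{Stab}{Stabilisation of tangencies}
\newtheorem*{Sinks}{Infinitely many sinks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\dist}{dist}

\title[Stabilisation of holomorphic tangencies]{Homoclinic tangencies of holomorphic maps:\\ stabilisation and infinitely many sinks in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

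\begin{document}

\begin{abstract}
We study holomorphic one-parameter families of diffeomorphisms, in any complex dimension, that unfold a homoclinic tangency in general position. The saddle may have any index. We prove that the tangency is a limit of open sets of parameters where the saddle lies in a hyperbolic set with a robust tangency. If the saddle is sectionally dissipative, generic maps in these sets have infinitely many sinks. This is the holomorphic counterpart of the theorems of Palis--Viana, Romero, and Gonchenko--Turaev--Shilnikov. The two-dimensional case was announced by Avila, Lyubich, and Zhang. The proof uses a renormalisation scheme converging to the quadratic family. The scheme yields a horseshoe whose pieces form fine grids, and a second, very thin, horseshoe that is almost dense modulo the lattice of these grids at every scale.
\end{abstract}

\maketitle

\section{Introduction}

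Palis' programme \cite{Pa} singles out homoclinic tangencies and heterodimensional cycles as the sources of nonhyperbolic dynamics. A small perturbation destroys either configuration. To account for open sets of nonhyperbolic systems, one must therefore \emph{stabilise} it: after perturbation, the saddles should belong to hyperbolic sets whose tangency or cycle cannot be removed.

For tangencies of real $C^r$ diffeomorphisms, $r\geqslant2$, this was achieved by Newhouse \cite{Ne} on surfaces. Higher dimensions were treated by Palis and Viana \cite{PV}, Romero \cite{Ro}, and Gonchenko, Turaev, and Shilnikov \cite{GTS}. All these results rest on the gap lemma for Cantor sets of the line.

For holomorphic maps there are two further obstacles. The Cantor sets lie in $\C$, where the gap lemma does not apply, and there are no local perturbations. We first discuss dimension two. Buzzard \cite{Bu} constructed polynomial automorphisms of large degree with robust tangencies. Criteria for stable intersections of planar Cantor sets were given by Biebler \cite{Bi2} and by Ara\'ujo and Moreira \cite{AM}. The latter record as open the question whether a holomorphic tangency is always close to robust ones. Avila, Lyubich, and Zhang have announced a positive answer for quadratic tangencies of dissipative maps in dimension two; see the account in \cite{Du}.

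In dimension three, Biebler \cite{Bi1} used blenders to construct automorphisms of low degree with robust tangencies. These are examples, and we know of no result in dimension at least three that stabilises a given tangency. The problem does not reduce to the two-dimensional one, because centre manifolds of holomorphic maps are in general not holomorphic.

In this paper we solve the problem for \emph{simple} unfoldings. This means that the tangency is quadratic, unfolds with nonzero speed, and is in general position with respect to the strong invariant directions, and that the leading multipliers $\lambda,\sigma$ of the saddle are simple and satisfy $|\lambda\sigma|\ne1$; see Section~\ref{s.setting}. Our results are the following; Theorem~\ref{t.main} gives the details.

\begin{Stab}
In every complex dimension and for every index, a homoclinic tangency can be stabilised inside any simple one-parameter unfolding.
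\end{Stab}

\begin{Sinks}
If moreover the saddle has a single unstable multiplier and $|\lambda\sigma|<1$, then the tangency is a limit of open sets of parameters where generic maps have infinitely many sinks.
\end{Sinks}

\subsection{Our approach: a renormalisation scheme leading to grids}

We follow the strategy that D\'iaz and P\'erez \cite{DP}, building on \cite[Chapter 6]{PT}, used to stabilise nontransverse heterodimensional cycles. It has four ingredients: \textbf{(a)} a renormalisation scheme along the nontransverse orbit, \textbf{(b)} its convergence to a family of endomorphisms, \textbf{(c)} a hyperbolic set of the limit family with a robust intersection property, and \textbf{(d)} the analysis of how this set is connected to the initial saddle. The strategy suits the holomorphic setting, since the robust object is found in the limit family and need not be built by perturbation.

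In \cite{DP} the set in \textbf{(c)} is a blender-horseshoe, whose stable manifold meets every disc of an open family. Our limit family is $p_c(X)=X^2+c$, and it has no such set. We replace \textbf{(c)} by two statements.

\textbf{(c$'$)} Some quadratic polynomials have horseshoes whose pieces lie on grids of mesh about $1/R$. The grids are modelled on a fixed lattice $\cL$, and the pieces have size about $1/(R\log^2R)$.

\textbf{(c$''$)} The scheme also yields a thin horseshoe with the following property. At every place and scale, a window of size $\exp(K\log^2(1/\delta))$ contains a set of unstable leaves that is $\delta$-dense modulo $\cL$.

For $\delta=(\log R)^{-3}$ this window is much smaller than any power of $R$. So some leaf of the thin horseshoe always falls into a piece of the grid, and the argument can be repeated inside that piece. The first horseshoe thus acts as a blender for the whole unstable lamination of the second.

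\subsection{Stabilisation and sinks: precise statements}

A transitive hyperbolic set $\Lambda$ of a holomorphic diffeomorphism $f$ has a continuation $\Lambda_g$ for every holomorphic map $g$ close to $f$ in the compact-open topology. It has a \emph{robust tangency} if $W^s(\Lambda_g)$ and $W^u(\Lambda_g)$ have a nontransverse intersection for every such $g$.

\begin{theorem}\label{t.main}
Let $(f_\mu)_{\mu\in\D}$ be a simple unfolding of a homoclinic tangency of a saddle $P$, in a complex manifold of dimension $d\geqslant2$. There is an open set $\mathcal N\subset\D$ with $0\in\overline{\mathcal N}$ such that:
\begin{itemize}
\item[(i)] for every $\mu\in\mathcal N$, the continuation of $P$ belongs to a transitive hyperbolic set of $f_\mu$ with a robust tangency;
\item[(ii)] if $\dim W^u(P)=1$ and $|\lambda\sigma|<1$, then $f_\mu$ has infinitely many sinks for every $\mu$ in a residual subset of $\mathcal N$.
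\end{itemize}
\end{theorem}

\subsection{Steps of the proof}

We apply the renormalisation scheme twice.

\smallskip\noindent(1) \emph{Near $c=i$ the scheme gives a thin horseshoe $\Gamma$ with property} \textbf{(c$''$)}; see Proposition~\ref{p.thin}. A saddle $Q\in\Gamma$ is homoclinically related to $P$ and has a simple tangency of its own; see Proposition~\ref{p.embed}.

\smallskip\noindent(2) \emph{At the tangency of $Q$ the scheme gives a horseshoe $\Gamma'$ with grids}; see Proposition~\ref{p.grids}. The number $R$ is chosen after $\Gamma$. The two horseshoes are homoclinically related, and $W^u(\Gamma)$ is tangent to $W^s(\Gamma')$.

\smallskip\noindent(3) \emph{This tangency is robust}; see Proposition~\ref{p.superposition}.

\begin{remark}
We claim no priority for $d=2$. We have not seen the proof of Avila, Lyubich, and Zhang, so we cannot compare it with ours, and we do not use their result. The grids come from the double parabolic implosion by which Shishikura \cite{Sh1} obtained hyperbolic sets of dimension close to two. Step (3) is a recurrence argument in the spirit of blenders \cite{BD} and of \cite{MY}. Complex renormalisation near a tangency goes back to Gavosto \cite{Ga}.
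\end{remark}

\subsection*{Organisation of the paper}
Section~\ref{s.setting} fixes the setting. Section~\ref{s.aligned} extracts one-dimensional geometry from higher-dimensional horseshoes. The grids are built in Section~\ref{s.grids}, and the renormalisation scheme is stated in Section~\ref{s.ren}. Theorem~\ref{t.main} is proved in Sections~\ref{s.embed}--\ref{s.robust}. Section~\ref{s.calc} is an appendix with the calculations for the scheme.

\section{The bifurcation setting}\label{s.setting}

Let $f_\mu\colon U\to M$, $\mu\in\D$, be a holomorphic family of injective maps, where $U$ is an open subset of a complex manifold $M$. Let $P$ be a saddle of $f_0$ with stable and unstable dimensions $d_s,d_u\geqslant1$. Passing to an iterate, we take $P$ fixed. Let $T$ be a nontransverse homoclinic point of $P$. We use maximum norms on $\C^k$, and $C$ denotes constants that may change from line to line.

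\subsection{Simple unfoldings}

The family is a \emph{simple unfolding} if the following conditions hold.

\smallskip\noindent\textbf{(A)} \emph{Leading multipliers.} There are simple multipliers $\lambda,\sigma$ of $P$ with $|\lambda|<1<|\sigma|$ and $|\lambda\sigma|\ne1$. No other multiplier has modulus in $[|\lambda|,|\sigma|]$.

\smallskip\noindent\textbf{(B)} \emph{General position.} The closure of the orbit of $T$ has a dominated splitting $E^{ss}\oplus E^c\oplus E^{uu}$ into complex bundles of dimensions $d_s-1$, $2$, $d_u-1$. Moreover, $T\notin W^{uu}(P)$ if $|\lambda\sigma|<1$, and $T\notin W^{ss}(P)$ if $|\lambda\sigma|>1$.

\smallskip\noindent\textbf{(C)} \emph{Generic unfolding.} The tangency is quadratic and unfolds with nonzero speed, as defined in Section~\ref{ss.gap}.

\smallskip
The existence of the splitting amounts to two transversality conditions at $T$, between each strong direction and the opposite extended invariant manifold. Condition \textbf{(B)} is empty when $d=2$.

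Replacing the maps by their inverses if necessary, we assume from now on that $|\lambda\sigma|<1$. Dominated splittings persist. So, after shrinking $U$ and the parameter disc, the maximal invariant set of each $f_\mu$ has a splitting as in \textbf{(B)}. All our constructions take place in this set.

\subsection{The gap function}\label{ss.gap}

Let $T$ now be a tangency between $W^u(Q)$ and $W^s(Q')$, where $Q,Q'$ are saddles of index $d_u$ and the orbit of $T$ lies in the maximal invariant set. Comparing growth rates gives
\[
E^{ss}\subset T_TW^s\subset E^{ss}\oplus E^c,\qquad E^{uu}\subset T_TW^u\subset E^c\oplus E^{uu}.
\]
Hence, for some line $L\subset E^c$,
\begin{equation}\label{e.line}
T_TW^s=E^{ss}\oplus L,\qquad T_TW^u=L\oplus E^{uu}.
\end{equation}

Take coordinates $(t,a,y,z)$ centred at $T$, with axes tangent to $L$, to a complement of $L$ in $E^c$, to $E^{ss}$, and to $E^{uu}$. The two manifolds are graphs $(a,y)=\psi_0(t,z)$ and $(a,z)=\phi_0(t,y)$ of maps vanishing to second order. For $(\psi,\phi)$ near $(\psi_0,\phi_0)$, solve $y=\psi^y(t,z)$, $z=\phi^z(t,y)$ for $y(t),z(t)$, and put
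\[
D(t)=\psi^a(t,z(t))-\phi^a(t,y(t)).
\]
The tangency is \emph{quadratic} if $D''(0)\ne0$ for $(\psi_0,\phi_0)$. In that case $D$ has a unique critical point near $0$, and we call its critical value the \emph{gap} $\Delta(\psi,\phi)$.

The gap is holomorphic in $(\psi,\phi)$ and vanishes exactly when the graphs are tangent. Its differential at $(\psi_0,\phi_0)$ is
\begin{equation}\label{e.dgap}
(\dot\psi,\dot\phi)\longmapsto\dot\psi^a(0)-\dot\phi^a(0).
\end{equation}
The \emph{speed} of an unfolding is the derivative of the gap with respect to $\mu$.

\section{Aligned horseshoes}\label{s.aligned}

We use the Earle--Hamilton theorem \cite{EH} in the following form. Holomorphic maps from a ball of a Banach space into the concentric ball of half the radius contract the Carath\'eodory metric by a uniform factor.

\subsection{Branches and horizontal discs}

Fix a chart containing the closed box $\overline\D{}^k\times\overline\D{}^l$, with coordinates $(\xi,\eta)$. A \emph{branch} of a map $f$ consists of a positive iterate $F$ and holomorphic maps $A,B$ such that
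\[
F\big(A(\xi,\eta),\eta\big)=\big(\xi,B(\xi,\eta)\big).
\]
Here $A,B$ are defined near the closed box and take values in $\frac12\D^k$ and $\frac12\D^l$. Branches persist under perturbation.

Consider finitely many branches, indexed by letters. By the usual graph transform, each bi-infinite word is the itinerary of exactly one orbit. These orbits form a transitive hyperbolic set, which we call a \emph{horseshoe}. The coding need not be injective. Each one-sided sequence $\bz$ defines a local stable leaf $W(\bz)$, which is a graph over $\eta$.

A \emph{horizontal disc} is the graph of a holomorphic map $\gamma\colon\D^k\to\D^l$. Its image under the branch $i$ contains a horizontal disc $\gamma_i$. In the coordinate $\xi$, the inverse branch from $\gamma_i$ to $\gamma$ is a map $G_i\colon\D^k\to\frac12\D^k$. Both $\gamma_i$ and $G_i$ depend holomorphically on $\gamma$.

Let $\varepsilon_0$ be a small constant, depending only on the dimension, which is fixed in the proofs of this section.

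\begin{defi}
The horseshoe is \emph{aligned} if for all $i$ and $\gamma$ there is $\beta\in\C$, bounded away from $0$, such that
\[
|\beta|\leqslant\varepsilon_0,\qquad \|dG_i-\beta\,e_1\otimes d\xi_1\|\leqslant\varepsilon_0|\beta|\quad\text{on }\D^k.
\]
\end{defi}

Our examples satisfy these bounds with $\varepsilon_0/2$, so they remain aligned under perturbation.

\subsection{States and positions of leaves}

A \emph{state} is a pair $Z=(\gamma,\ell)$, where $\gamma$ is a horizontal disc with $\sup|\gamma|<1$ and $\ell\colon\D^k\to\C$ is holomorphic with
\[
\ell(0)=0,\qquad\partial_1\ell(0)=1,\qquad\sup\|d\ell-d\xi_1\|<\tfrac12 .
\]
The states form a ball $\cZ$ in an affine Banach space. Define $\kappa_i(Z)$ and $\cT_iZ=(\gamma_i,\ell_i)$ by
\[
\ell\circ G_i=\ell(G_i(0))+\kappa_i(Z)\,\ell_i,\qquad\partial_1\ell_i(0)=1.
\]
For a finite word $w$, we apply its letters in order and get a state $Z_w=(\gamma_w,\ell_w)$, an inverse branch $G_w$, and a \emph{scale} $s_w=s_w(Z)$. The scale is the product of the factors $\kappa_i$, so that $\ell\circ G_w=\ell(G_w(0))+s_w\ell_w$.

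\begin{lemma}\label{l.states}
For an aligned horseshoe, $\cT_i$ maps $\cZ$ into the ball of half the radius, and $|\beta|/3\leqslant|\kappa_i|\leqslant2|\beta|$. There are $C$ and $\theta<1$ such that, for all words $w$ and states $Z,\tilde Z$,
\[
\|Z_w-\tilde Z_w\|\leqslant C\theta^{|w|},\qquad|s_w(\tilde Z)|\leqslant C|s_w(Z)|,\qquad\|dG_w\|\leqslant C|s_w(Z)|.
\]
Two leaves whose sequences begin with $w$ are at distance at most $C|s_w|$.
\end{lemma}

\begin{proof}
The set $G_i(\D^k)\subset\frac12\D^k$ has diameter $O(\varepsilon_0)$. By Cauchy's estimates,
\[
d(\ell\circ G_i)=\beta\,\partial_1\ell(G_i(0))\,\big(d\xi_1+O(\varepsilon_0)\big).
\]
This gives the first sentence, and Earle--Hamilton gives the first inequality. The functions $\log\kappa_i$ are holomorphic with bounded real part, hence Lipschitz on the smaller ball. Summing a geometric series gives the second inequality.

Apply the second inequality to $\tilde\ell=\xi_1$ and to $\tilde\ell=\xi_1+\xi_j/4$, $j\geqslant2$. This bounds every component of $dG_w$. For the last sentence, use the constant discs $\gamma\equiv\eta$.
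\end{proof}

The \emph{position} $\pos(Z,\bz)$ is the value of $\ell$ at the point where $\gamma$ meets $W(\bz)$. It is holomorphic in $Z$, has modulus less than $1$, and satisfies
\begin{equation}\label{e.pos}
\pos(Z,w\bz)=\ell(G_w(0))+s_w\pos(Z_w,\bz).
\end{equation}

\subsection{The gap between two laminations}

Let $\Gamma$ be aligned for $f^{-1}$, with $k=d_s$, and let $\Gamma'$ be aligned for $f$, with $k=d_u$. Let $Q\in\Gamma$ and $Q'\in\Gamma'$ be the saddles with constant itineraries $0$ and $\alpha$. Suppose that $W^u(Q)$ and $W^s(Q')$ have a quadratic tangency $T$ as in Section~\ref{ss.gap}.

\begin{prop}\label{p.gap}
For $g$ near $f$ there are states $Z,Z'$ of $\Gamma_g,\Gamma'_g$ and numbers $S,S'\ne0$, all continuous in $g$. There is also a function $\Delta_g(\bx,\bz)$, continuous in all variables and defined near $(0^\infty,\alpha^\infty)$, with the following properties.
\begin{enumerate}
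\item $\Delta_f(0^\infty,\alpha^\infty)=0$, and each zero of $\Delta_g$ gives a tangency between $W^u(\Gamma_g)$ and $W^s(\Gamma'_g)$.
\item For every $\varepsilon>0$ there are $m$ and a neighbourhood of $f$ in which the following holds. If $\bx,\tilde\bx$ have a common prefix $v$ beginning with $0^m$, and $\bz,\tilde\bz$ have a common prefix $w$ beginning with $\alpha^m$, then
\begin{multline*}
\Delta_g(\tilde\bx,\tilde\bz)-\Delta_g(\bx,\bz)=S\big[\pos(Z,\tilde\bx)-\pos(Z,\bx)\big]\\
-S'\big[\pos(Z',\tilde\bz)-\pos(Z',\bz)\big]+\mathrm{err},
\end{multline*}
where $|\mathrm{err}|\leqslant\varepsilon\big(|Ss_v(Z)|+|S's_w(Z')|\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
The disc $\Sigma=\{t=0,\,y=0\}$ is transverse to $W^s(Q')$. Its iterates therefore contain horizontal discs converging to $W^u_{\rm loc}(Q')$. We claim that, on a sufficiently late one, the function $a|_\Sigma$ reads $\mathrm{const}+S'\ell$ for some state $Z'=(\gamma,\ell)$.

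Let $(\gamma_*,\ell_*)$ be the fixed point of $\cT_\alpha$. At $Q'$, the covector $d\ell_*=d\xi_1+O(\varepsilon_0)$ is an eigencovector of $dG_\alpha$ with eigenvalue $\kappa_\alpha$. On its kernel, $dG_\alpha$ has norm $O(\varepsilon_0|\kappa_\alpha|)$. Hence this kernel is $E^{uu}(Q')$.

The kernel of $da|_\Sigma$ at $T$ is $E^{uu}(T)$, and its iterates converge to $E^{uu}(Q')$. So on some iterate of $\Sigma$, the linear part of $a$ at the orbit of $T$ is a nonzero multiple of the function of a state. After $j$ more letters $\alpha$, this linear part has scale $s_{\alpha^j}$. By Lemma~\ref{l.states}, the remainder and its derivative are $O(|s_{\alpha^j}|^2)$. This proves the claim, which persists for $g$ near $f$.

The same argument for $f^{-1}$ and the disc $\{t=0,\,z=0\}$ gives $S$ and $Z$. Transport the leaves of the two horseshoes to $T$ by the iterates just used, and let $\Delta_g$ be their gap. This gives (1). For (2), use \eqref{e.dgap}, the continuity of the differential of the gap, and the last sentence of Lemma~\ref{l.states}.
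\end{proof}

\section{Grids in the quadratic family}\label{s.grids}

Let $\mathcal M$ be the Mandelbrot set. The next proposition reorganises the construction of \cite{Sh1} so as to record where the pieces lie.

\begin{prop}\label{p.grids}
There are a lattice $\cL\subset\C$ and $C>0$ such that the following holds for all large $R$. There are $c_R\in\partial\mathcal M$, an affine coordinate $\xi$, and finitely many inverse branches $g_i$ of iterates of $p_{c_R}$, defined on $\{|\xi|<2\}\subset\{|X|<1\}$, such that:
\begin{enumerate}
\item $|g_i(0)|\leqslant1/3$, $|g_i'(0)|\leqslant C/R$, and $|g_i'(\xi)/g_i'(0)-1|\leqslant C/\log R$;
\item for every $|\xi|\leqslant1/5$ there are $\tau,t_0\in\C$ with $1/(CR)\leqslant|\tau|\leqslant C/R$ such that, for each $\omega\in t_0+\cL$ with $|\omega|\leqslant R^{1/4}$, some branch satisfies
\[
|g_i(0)-\xi-\tau\omega|\leqslant CR^{-1/2}|\tau|,\qquad|g_i'(0)|\geqslant\frac{|\tau|}{C\log^2R}.
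\]
\end{enumerate}
\end{prop}

\subsection{Parabolic implosion}

Let $H(z)=z+Az^2+\cdots$, $A\ne0$, be holomorphic on an open set. Its \emph{basin} $\mathcal B$ is the set of points near which the iterates are defined and tend uniformly to $0$.

There is an attracting Fatou coordinate $\Phi\colon\mathcal B\to\C$ with $\Phi\circ H=\Phi+1$. There is also a univalent map $\varphi$ on a sector $\mathcal S=\{|\arg(-w-w_0)|<2\pi/3\}$ such that
\[
H(\varphi(w-1))=\varphi(w),\qquad\varphi(w)\sim-\frac1{Aw},\qquad\varphi'(w)\sim\frac1{Aw^2}\quad(w\to\infty).
\]
The set $\mathcal B\cup\varphi(\mathcal S)$ contains a punctured neighbourhood of $0$.

The map $E=\Phi\circ\varphi$ commutes with $w\mapsto w+1$, and we extend it by this rule. Through $\mathrm e(w)=e^{2\pi iw}$ it induces the \emph{horn map} $\widehat H$. The horn map fixes $0$ and $\infty$ and is conformal at both. We normalise $\Phi$ so that $\widehat H'(0)=1$.

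\begin{theorem}[Douady, Lavaurs, Shishikura; see \cite{La}, {\cite[\S4]{Sh1}}, \cite{Sh2}]\label{t.implosion}
Let $H_n\to H$ locally uniformly, with $H_n(0)=0$ and $H_n'(0)=e^{2\pi i\alpha_n}$, where $\alpha_n>0$ and $1/\alpha_n-n\to0$.
\begin{enumerate}
\item If $K\subset\mathcal B$ is compact, $k\in\Z$, and $\Phi(K)+k\subset\mathcal S$, then $H_n^{n+k}\to\varphi\circ(\Phi+k)$ uniformly on $K$. The orbits stay in a compact subset of the domain of $H$.
\item There are holomorphic maps $\varphi_n\to\varphi$ and $\widehat H_n\to\widehat H$, with $\widehat H_n(0)=0$ and $\widehat H_n'(0)=e^{-2\pi i/\alpha_n}$, having the following property for large $n$. Suppose that $\widehat H_n^m(\mathrm e(w))=\mathrm e(w')$ with $m\geqslant1$, that $w,w'$ lie in a given compact subset of $\mathcal S$, and that the first $m$ points of this orbit lie in a given compact subset of the domain of $\widehat H$. Then $\varphi_n(w')=H_n^k(\varphi_n(w))$ for some $k\geqslant1$.
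\end{enumerate}
\end{theorem}

If the $H_n$ are polynomials and $w'$ is a holomorphic function of $w$ on a disc, the identity principle allows us to take $k$ constant in (2).

Put $H_0(z)=z+z^2$, $H_1=\widehat H_0$, and $H_2=\widehat H_1$. Let $\Omega_j$ be the domain of $H_j$, and index $\varphi,E,\mathcal B$ in the same way. We need the following facts from \cite[\S5]{Sh1} and \cite{Sh2}. Both $H_1''(0)$ and $H_2''(0)$ are nonzero. On the components of $\Omega_2$ containing $0$ and $\infty$, punctured at these points, $H_2$ is a branched covering of $\C^*$ with one and the same critical value $v$.

\begin{lemma}\label{l.repelling}
The fixed point $\infty$ of $H_2$ is repelling.
\end{lemma}

\begin{proof}
The inverse branches at $0$ and $\infty$ extend univalently to $\{|z|<|v|\}$ and $\{|z|>|v|\}$, and their images are disjoint. By Gr\"otzsch's inequality, the product of the conformal radii of the two images is at most $1$, with equality only for complementary round discs centred at $0$ and $\infty$. Equality would make $H_2$ linear near $0$, whereas $H_2''(0)\neq0$. So the product of the two multipliers has modulus greater than $1$, and $H_2'(0)=1$.
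\end{proof}

Koenigs' theorem now gives $\nu$ with $\operatorname{Im}\nu>0$ and a univalent map $L(W)=W+o(1)$ on a lower half-plane such that
\[
L(W+1)=L(W)+1,\qquad L\circ E_1=L+\nu.
\]
Our lattice is $\cL=\Z+\nu\Z$.

\subsection{Returning to the parabolic point}

\begin{lemma}\label{l.return}
There is a disc $B$ in the range of $L$ on which a composition
\[
\chi=H_0^{j_0}\circ\varphi_0\circ\mathrm e^{-1}\circ H_1^{j_1}\circ\varphi_1\circ\mathrm e^{-1}\circ H_2^{j_2}\circ\mathrm e\circ L^{-1}
\]
is defined and univalent, with $0\in\chi(B)$. Here $\mathrm e^{-1}$ denotes branches with values in the sectors.
\end{lemma}

\begin{proof}
Let $J$ be the Julia set of $H_0$. Then $\partial\Omega_1=\mathrm e(\varphi_0^{-1}(J))$. Points of $J$ are accumulated by the basin of infinity, so $\partial\Omega_1$ lies in the closure of the exterior of $\Omega_1$.

Let $O$ be a small disc meeting $\partial\mathcal B_1$. If all iterates of $H_1$ were defined on $O$, they would form a normal family by Montel's theorem. They would then tend to $0$ on $O$, which is impossible. So there is a first iterate $H_1^{j}(O)$ not contained in $\Omega_1$. It is connected and meets $\Omega_1$, hence it meets $\partial\Omega_1$.

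Applying this near $0\in\partial\mathcal B_1$, we find an open subset of $\varphi_1(\mathcal S)$ outside $\mathcal B_1$. Thus $\Omega_2$ has nonempty exterior. By Lemma~\ref{l.repelling} and the same reasoning, every disc about $\infty$ has an $H_2$-iterate meeting $\partial\Omega_2=\mathrm e(\varphi_1^{-1}(\partial\mathcal B_1))$.

All the maps involved are open. So, on some disc, a composition of the stated form with $j_0=0$ takes a value in $J$. The set $J$ is perfect, contains no critical point, and preimages of $0$ are dense in it. We choose such a preimage that is attained at a noncritical point, and shrink the disc.
\end{proof}

\subsection{Proof of Proposition~\ref{p.grids}}

Let $H_{0,n}(z)=e^{2\pi i\alpha_n}z+z^2$ with $1/\alpha_n=n-1/n$. This polynomial has a neutral fixed point, so it is conjugate by a translation to some $p_c$ with $c\in\partial\mathcal M$. The maps $\widehat H_{0,n}$ converge to $H_1$ and have multiplier $e^{2\pi i/n}$ at $0$. Hence Theorem~\ref{t.implosion}(1) applies to them.

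On the disc $D(-iR,R/4)$ define
\[
\psi=\varphi_0\circ\mathrm e^{-1}\circ\varphi_1\circ L^{-1},
\]
using a branch of $\mathrm e^{-1}$ with bounded real part. This branch takes values $\frac i{2\pi}\log R+O(1)$. So $\psi$ is univalent, and
\[
|\psi|\asymp\frac1{\log R},\qquad|\psi'|\asymp\frac1{R\log^2R}.
\]

Let $\omega=k-j\nu\in\cL$ satisfy $B+\omega\subset D(-iR,R/4)$; then $j\geqslant1$. In the coordinate $L$, translation by $-\omega$ agrees with $E_1^j$ modulo $\Z$. We apply Theorem~\ref{t.implosion}(1) $j+j_2$ times to $\widehat H_{0,n}$, and then Theorem~\ref{t.implosion}(2) to $H_{0,n}$. This shows that
\[
z\longmapsto\chi(\psi^{-1}(z)-\omega)
\]
is a locally uniform limit on $\psi(B+\omega)$ of positive iterates of $H_{0,n}$. Its inverse
\[
g_\omega(z)=\psi\big(\omega+\chi^{-1}(z)\big)
\]
is therefore a locally uniform limit on $\chi(B)$ of inverse branches.

Set $z_R=\psi(-iR)$, $r=R|\psi'(-iR)|/100$, and $\xi=(z-z_R)/r$. Then $r\asymp(\log R)^{-2}$. By Koebe's theorem, the disc $\{|\xi|<2\}$ lies in $\psi(D(-iR,R/8))$. For large $R$ it also lies in a fixed compact subset of $\chi(B)$. We keep the branches whose centres satisfy $|g_\omega(0)|<1/4$ in the coordinate $\xi$. Koebe's distortion theorem for $\psi$ and $\chi^{-1}$ gives (1).

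Given $|\xi|\leqslant1/5$, let $W=\psi^{-1}(z_R+r\xi)$, $\tau=\psi'(W)/r$, and $t_0=\chi^{-1}(z_R)-W$. Then $|\tau|\asymp1/R$, and $\psi''/\psi'=O(1/R)$ near $W$. For $|\omega+t_0|\leqslant R^{1/4}$, Taylor's formula gives
\[
g_\omega(0)=\xi+\tau(\omega+t_0)+O(R^{-1/2}|\tau|),\qquad|g_\omega'(0)|\asymp r|\tau|.
\]
This is (2) for the limit branches. They are finitely many, so it remains to take $n$ large.\qed

\section{The renormalisation scheme}\label{s.ren}

The scheme describes the orbits that spend $n$ iterates near $P$ and then follow the tangency once. Put $r_n=|\sigma|^{n/2}$. The next proposition is proved in Section~\ref{s.calc}.

\begin{prop}\label{p.ren}
Consider a simple unfolding with $|\lambda\sigma|<1$. For large $n$ there are a holomorphic change of parameter $\mu_n(c)\to0$, numbers $b_n\ne0$ tending exponentially to $0$, and coordinates $(X,V,Y)\in\C\times\C^{d_u-1}\times\C^{d_s}$ with the following properties. Their domains exhaust $\C^d$. A certain iterate of $f_{\mu_n(c)}$, the \emph{return map}, sends $(X,V,Y)$ to $(\bar X,\bar V,\bar Y)$ if and only if
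\begin{equation}\label{e.ren}
\bar X=X^2+c+\epsilon_1,\qquad V=\epsilon_2,\qquad\bar Y=Xe_1+\epsilon_3,
\end{equation}
where the $\epsilon_j$ are holomorphic functions of $(c,X,Y,\bar X,\bar V)$. Moreover, for bounded $c$:
\begin{enumerate}
\item On compact sets, $\epsilon_j\to0$, $\partial_Y\epsilon_1=b_n(dY_1+o(1))$, and $\partial_Y\epsilon_3=o(b_n)$.
\item The domain of $Y$ has size $O(r_n^2)$. For each point $Y^0$ in it there is a number $\vartheta(Y^0)=O(|b_n||Y^0|)$ such that
\[
\epsilon_1=\vartheta(Y^0)+o(\varrho),\qquad\epsilon_2=O(\varrho/r_n),\qquad\epsilon_3=o(\varrho)
\]
whenever $\varrho:=1+|X|+|\bar X|+|\bar V|+|Y-Y^0|=O(r_n)$.
\item $W^u(P)$ contains a disc $\{Y=\mathrm{const},\ |X|,|V|<r_n\}$. The manifold $W^s(P)$ contains a graph over the domain of $Y$ on which $V=O(r_n)$ and $X=X^0(1+o(1))$, with $|X^0|\asymp r_n$.
\end{enumerate}
\end{prop}

Let $|c_0|\leqslant2$, and let $D\subset\{|X|<2\}$ be a disc. Let $g$ be an inverse branch of $p_{c_0}^k$ mapping $\overline D$ into the concentric open disc of half the radius. The corresponding orbits avoid $0$, so the implicit function theorem applies at each of the $k$ steps. On the box $D\times\D^{d_u-1}\times10\D^{d_s}$, the $k$-th iterate of the return map is thus given by
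\begin{equation}\label{e.branch}
(X,V)=(g(\bar X),0)+o(1),\qquad\bar Y=p_{c_0}^{k-1}(g(\bar X))\,e_1+o(1).
\end{equation}
The errors are holomorphic in $(\bar X,\bar V,Y)$ and tend to $0$ as $n\to\infty$ and $c\to c_0$. After normalising the box, \eqref{e.branch} is a branch of $f$ with $\xi=(X,V)$. It is also a branch of $f^{-1}$ with $\xi=Y$.

\section{Proof of Theorem~\ref{t.main}: new tangencies and homoclinic relations}\label{s.embed}

\begin{prop}\label{p.embed}
Let $c_0\in\partial\mathcal M$, and let $X_0$ be a repelling periodic point of $p_{c_0}$. There are $c'$ arbitrarily close to $c_0$ and $c_n\to c'$ such that, for infinitely many $n$, the saddle $Q$ of $f_{\mu_n(c_n)}$ continuing $X_0$ has the following properties.
\begin{enumerate}
\item Its orbit has a quadratic homoclinic tangency that unfolds with nonzero speed. If $X_0$ is fixed, this unfolding is simple, and the product of the leading multipliers has modulus less than $1$.
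\item It is homoclinically related to $P$.
\end{enumerate}
\end{prop}

By Montel's theorem there is $c'$ near $c_0$ such that the critical orbit of $p=p_{c'}$ lands on the continuation of $X_0$, still denoted $X_0$. Let $x(c)$ be the continuation of the preperiodic point $c'$. By the transversality theorem for Misiurewicz parameters \cite[Chapter V]{DH}, the zero of $c-x(c)$ at $c'$ is simple.

A \emph{horizontal disc at $x$} will mean a graph of $Y$ over a fixed neighbourhood of $(x,0)$ that stays bounded as $n\to\infty$. A \emph{vertical disc at $x$} will mean a graph of $(X,V)$ over an arbitrarily large fixed ball that converges to $(x,0)$. Two such discs at the same point meet transversely.

By \eqref{e.ren}, if $x\ne0$, the image of a horizontal disc at $x$ contains one at $p(x)$. Likewise, the preimage of a vertical disc at $p(x)$ contains one at $x$. The manifolds $W^u(Q)$ and $W^s(Q)$ contain such discs at $X_0$.

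\subsection{The tangency}

The preimages of $0$ accumulate on $X_0$, and $0$ is not periodic. Hence $W^u(Q)$ contains a horizontal disc at $0$, and $W^s(Q)$ contains a vertical disc at $x(c)$. After eliminating $V$ and $\bar Y$, the image of the first disc meets the second at the solutions of
\[
X^2+c-x(c)+o(1)=0.
\]
This gives a quadratic tangency with nonzero speed at some $c_n\to c'$.

Suppose that $X_0$ is fixed. The splitting in \textbf{(B)} is inherited from the maximal invariant set. It also shows that the leading multipliers of $Q$ are simple and separated from the others. One tends to $p'(X_0)$ and the other to $0$.

On $W^u_{\rm loc}(Q)$, the inverse of the return map is close to $(X,V)\mapsto(p^{-1}(X),0)$. So $W^{uu}_{\rm loc}(Q)$ is close to $\{X=X_0\}$. The orbit of tangency has a point of $W^u_{\rm loc}(Q)$ near a preimage of $0$, so it is not in $W^{uu}(Q)$. This proves (1).

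\subsection{The intersection of $W^u(Q)$ and $W^s(P)$}

Suppose that $W^s(P)$ contains a graph over $\{|\bar Y|<|X^0|\}$ on which
\[
|\bar X/X^0-1|<1/4,\qquad\bar V=O(|X^0|),
\]
where $100\leqslant|X^0|=O(r_n)$. Proposition~\ref{p.ren}(3) provides such a graph. We pull it back using Proposition~\ref{p.ren}(2) with $Y^0=0$.

Take $|Y|<|X^0|$ and $|X/\sqrt{X^0}-1|\leqslant1/4$. By Earle--Hamilton, the third equation of \eqref{e.ren} determines $\bar Y$, with $|\bar Y|<|X^0|/2$. The first equation then reads $X^2/X^0-1=h(X,Y)$ with $|h|<0.3$. On the circle $|X/\sqrt{X^0}-1|=1/4$, the left side has modulus at least $7/16$. By Rouch\'e's theorem there is a unique solution $X(Y)$. The second equation gives $V=O(1)$.

We thus get a graph of the same kind, with $X^0$ replaced by $\sqrt{X^0}$. We repeat this until $|X^0|<100$. In the last step all variables are bounded. Along a subsequence, its outcome is therefore a vertical disc at a point $x$ with $|x|>7$.

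The critical orbit of $p$ is bounded by $2$. So the backward orbits of $x$ avoid $0$, and they accumulate on $X_0$. Hence $W^s(P)$ meets $W^u(Q)$ transversely.

\subsection{The intersection of $W^u(P)$ and $W^s(Q)$}

We construct graphs $Y=\gamma_j(X,V)$ in $W^u(P)$ over $\{|X|,|V|<\rho_j\}$, where $\rho_j\leqslant r_n$ and $\rho_j\to\infty$ with $n$. Writing $\vartheta_j=\vartheta(\gamma_j(0))$, we require
\[
|\gamma_j(X,V)-\gamma_j(0)|\leqslant C(|X|+|V|),\qquad|\vartheta_j|^{1/2}=o(\rho_j).
\]
Proposition~\ref{p.ren}(3) gives $\gamma_0$, with $\rho_0=r_n$. Passing to a subsequence, $\vartheta_j$ either converges or tends to infinity.

If it tends to infinity, put $\rho_{j+1}=|\vartheta_j|^{1/2}$. Take $|\bar X|,|\bar V|<\rho_{j+1}$ and $|X-\sqrt{-\vartheta_j}|\leqslant\rho_{j+1}/2$. The second equation of \eqref{e.ren} has a unique solution $V=o(1)$. The first reads $X^2+\vartheta_j=O(\rho_{j+1})$ and has a unique solution by Rouch\'e's theorem. The third defines $\gamma_{j+1}$, with $|\gamma_{j+1}|\leqslant2\rho_{j+1}$.

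Schwarz's lemma gives the first requirement for $\gamma_{j+1}$. The second follows from
\[
|\vartheta_{j+1}|\leqslant C|b_n||\vartheta_j|^{1/2}.
\]

Now $b_n$ is exponentially small and $\vartheta_0$ is at most exponentially large. So after a bounded number of steps $\vartheta_j$ converges, say to $\vartheta$. On bounded parts of $\gamma_j$ we then have $\bar X=X^2+c'+\vartheta+o(1)$. Thus $W^u(P)$ contains a horizontal disc at every point other than $c'+\vartheta$. Since $W^s(Q)$ contains vertical discs at both $X_0$ and $-X_0$, this completes the proof of Proposition~\ref{p.embed}.\qed

\section{Proof of Theorem~\ref{t.main}: density modulo a lattice}\label{s.thin}

The parameter $c=i$ lies in $\partial\mathcal M$. The polynomial $p_i$ has a fixed point $X_*$ with multiplier
\[
\chi=2X_*=1+\sqrt{1-4i},\qquad|\chi|=2.88\ldots,\qquad\arg\chi=-25.6\ldots^\circ.
\]

\begin{prop}\label{p.thin}
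For $c$ near $i$ and $n$ large, $f=f_{\mu_n(c)}$ has a horseshoe $\Gamma$ on the letters $0,1$ that is aligned for $f^{-1}$. Its saddle $Q$ with itinerary $0$ continues $X_*$.

There is $K$ such that the following holds for all maps near $f$ and all small $\delta>0$, with $N=\exp(K\log^2(1/\delta))$. Given a state $Z$, a sequence $\bx$, and $s,t_0\in\C$ with $0<|s|\leqslant1/N$, there is a sequence $\tilde\bx$ sharing a prefix $v$ with $\bx$ such that
\[
|s_v(Z)|\leqslant N|s|,\qquad\dist\Big(\frac{\pos(Z,\tilde\bx)-\pos(Z,\bx)}s,\ t_0+\cL\Big)\leqslant\delta.
\]
\end{prop}

We first show that scales can be prescribed with great precision by short words. We then choose a scale that spreads a fixed set of leaves over $\C/\cL$.

\subsection{A nonlinear horseshoe}

Let $\Psi$ be the entire function with $\Psi(0)=X_*$, $\Psi'(0)=1$, and $\Psi(\chi w)=p_i(\Psi(w))$. Let $g_0$ be the inverse branch fixing $X_*$. For an inverse branch $g$ acting near $X_*$, write $\hat g=\Psi^{-1}\circ g\circ\Psi$. The next argument is of a classical type; compare \cite{ES}.

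\begin{lemma}\label{l.nonlinear}
There is an inverse branch $g_1$ of an iterate of $p_i$, acting near $X_*$, whose first step sends $X_*$ to $-X_*$ and which satisfies $\hat g_1''(0)\ne0$.
\end{lemma}

\begin{proof}
The critical orbit avoids $X_*$, and the preimages of $-X_*$ accumulate on $X_*$. This gives a branch $g$ of some $p_i^{-k}$ with the required first step. The germ $A=\chi^k\hat g$ satisfies $\Psi\circ A=\Psi$ and $A(0)\ne0$.

Suppose that $A$ is affine. Then $\Psi$ is also invariant under $w\mapsto\chi A(w/\chi)$, and hence under a nonzero translation. A nonconstant periodic entire function has order at least $1$, whereas $\Psi$ has order $\log2/\log|\chi|<1$. So $\hat g''\not\equiv0$.

If $\hat g''(0)\ne0$, take $g_1=g$. Otherwise take $g_1=g\circ g_0^j\circ g$, with $j$ such that $\hat g''(\chi^{-j}\hat g(0))\ne0$.
\end{proof}

Take a small disc $D$ about $X_*$. After postcomposing $g_1$ with a power of $g_0$, both branches map $\overline D$ into the disc of half the radius. By \eqref{e.branch} they define a horseshoe $\Gamma$ of $f^{-1}$, with $\xi=Y/10$.

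To see that $\Gamma$ is aligned, pull back a disc $(\bar X,\bar V)=\gamma(\bar Y)$ by one step of \eqref{e.ren}. Differentiating and using Proposition~\ref{p.ren}(1), we get
\begin{equation}\label{e.onestep}
\frac{\partial\bar Y}{\partial Y}=\frac{-b_n}{2X-\partial_1\gamma^X(Xe_1)}\,\big(e_1\otimes dY_1+o(1)\big).
\end{equation}
The denominator is bounded away from $0$, because $D$ is small. It is also constant up to $o(1)$, as is the new disc. Composing such steps proves alignment.

The same formula describes the limit $n\to\infty$, $c\to i$. Let $k_j$ be the number of steps of the branch $j$. Then $\cT_j$ and $\kappa_j/(-b_n)^{k_j}$ converge uniformly on $\cZ$, say to $\cT_j^0$ and $\kappa_j^0$. For $X\in D$, let $Z(X)$ be the state formed by the constant disc $(X,0)$ and the function $\xi_1$. The maps $\cT_j^0$ take values in the line of these states, and
\begin{equation}\label{e.model}
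\cT_j^0Z(X)=Z(g_j(X)),\qquad\kappa_j^0(Z(X))=g_j'(X).
\end{equation}

\subsection{Prescribing scales}

Let $Z_*$ be the fixed point of $\cT_0$, and let $\kappa_*=\kappa_0(Z_*)$. Define
\begin{gather*}
\Sigma(Z)=\sum_{j\geqslant0}\log\frac{\kappa_0(\cT_0^jZ)}{\kappa_*},\qquad
\Theta(Z)=\log\kappa_1(Z)+\Sigma(\cT_1Z)-\Sigma(Z),\\
u_j=\Theta(\cT_0^j\cT_1Z_*)-\Theta(Z_*).
\end{gather*}

\begin{lemma}\label{l.digits}
There is $j_0$ such that, for $c$ near $i$, $n$ large, and all maps near $f_{\mu_n(c)}$,
\[
u_j\ne0\quad\text{and}\quad|\chi u_{j+1}/u_j-1|<1/100\qquad\text{for all }j\geqslant j_0.
\]
\end{lemma}

\begin{proof}
In the limit \eqref{e.model}, and up to an additive constant, $\Theta(Z(\Psi(w)))=\log\hat g_1'(w)$. Let $\mathbf e$ be the direction of the line of states $Z(X)$. By Lemma~\ref{l.nonlinear}, the limit of $d\Theta$ at $Z(X_*)$ does not vanish on $\mathbf e$. The differential $\mathsf D$ of $\cT_0^0$ at this state has range $\C\mathbf e$, and $\mathsf D\mathbf e=\mathbf e/\chi$.

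Put $\zeta_j=\cT_0^j\cT_1Z_*-Z_*$ and fix $\varepsilon>0$. For $j_0$ large and near the limit, we have $\zeta_{j+1}=\mathsf D\zeta_j+O(\varepsilon\|\zeta_j\|)$ for $j\geqslant j_0$. In the limit, $\zeta_{j_0}$ is a nonzero multiple of $\mathbf e$. Near the limit, induction therefore gives
\[
\zeta_j=t_j(\mathbf e+O(\varepsilon)),\qquad t_{j+1}/t_j=\chi^{-1}+O(\varepsilon),
\]
with constants independent of $j$. Thus $u_j=t_j(d\Theta(\mathbf e)+O(\varepsilon))$, and it suffices to take $\varepsilon$ small.
\end{proof}

We now fix $n$ and $c$. From here on constants may depend on them, but they are uniform for maps near $f$. We also enlarge $\theta<1$ when needed.

\begin{lemma}\label{l.scales}
Fix $C_0$. For every large integer $J$ there is $\Xi_J=O(J^2)$ with the following property. For each $|\zeta|\leqslant C_0$ there is a word $w$ ending with $0^J$ such that
\[
s_w(Z)=\exp\big(\Xi_J+\zeta+O(\theta^J)\big)\qquad\text{for all }Z\in\cT_0^J(\cZ).
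\]
\end{lemma}

\begin{proof}
For $j_0\leqslant j\leqslant J$, consider the block $B_j=1\,0^j\,1\,0^{2J-j}$. By Lemma~\ref{l.states} and the definitions of $\Sigma$ and $\Theta$, its scale at any state of $\cT_0^J(\cZ)$ is
\[
\exp\big(2J\log\kappa_*+2\Theta(Z_*)+u_j+O(\theta^J)\big).
\]
Each block ends with $0^J$, so blocks can be concatenated. It suffices to write $\zeta$, up to $O(\theta^J)$, as a sum of a fixed number $O(J)$ of terms $u_j$.

By Lemma~\ref{l.digits}, the ratios $u_{j+1}/u_j$ have modulus in $[1/3,2/5]$ and argument in $[25^\circ,27^\circ]$. Consider the first fifteen terms of modulus at most $|\zeta|/2$. One of them makes an angle smaller than $30^\circ$ with $\zeta$. Subtracting it lowers $|\zeta|$ by at least $C^{-1}\min(|\zeta|,1)$.

This step uses only indices $j\leqslant J$ as long as $|\zeta|\geqslant C|u_J|$. So after $O(J)$ steps the remainder is $O(|u_J|)$. We complete the sum with copies of $u_J$ to reach the fixed number of terms.
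\end{proof}

\subsection{Dense dilations}

The next lemma is proved by the second moment method, as in \cite{AP}.

\begin{lemma}\label{l.dilation}
There is $C=C(\cL)$ such that the following holds for small $\delta$. If $F\subset\C$ has $M\geqslant C\delta^{-4}$ points at mutual distances at least $\rho$, then $tF+\cL$ is $\delta$-dense for some $t$ with $0<|t|\leqslant CM/\rho$.
\end{lemma}

\begin{proof}
Let $\phi\geqslant0$ be a bump function of mean $1$ on $\C/\cL$, supported in the disc of radius $\delta$, with $\sum_k|\hat\phi(k)|=O(\delta^{-2})$. Let $t$ be a centred complex Gaussian variable whose real coordinates have standard deviation $\varsigma$. We take for $\varsigma$ a large constant times $M/\rho$.

For $k\ne0$ in the dual lattice and distinct $z,z'\in F$,
\[
\mathbb E\,e^{2\pi i\langle k,t(z-z')\rangle}=e^{-2\pi^2\varsigma^2|k|^2|z-z'|^2}\leqslant1/M.
\]
So $m_k=M^{-1}\sum_{z\in F}e^{2\pi i\langle k,tz\rangle}$ satisfies $\mathbb E|m_k|\leqslant\sqrt{2/M}$. By Markov's inequality, with positive probability we have both $\sum_{k\ne0}|\hat\phi(k)||m_k|<1$ and $0<|t|\leqslant2\varsigma$. For such $t$, the function $\sum_{z\in F}\phi(\cdot-tz)$ is positive everywhere.
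\end{proof}

\subsection{End of the proof of Proposition~\ref{p.thin}}

Choose $j$ minimal with $2^j\geqslant C(\delta/2)^{-4}$, and let
\[
F=\big\{\pos(Z_*,u0^\infty):u\in\{0,1\}^j\big\}.
\]
The images of $G_0$ and $G_1$ lie near $X_*e_1/10$ and $-X_*e_1/10$. So, in every state, sequences with different first letters have positions at a definite distance. By \eqref{e.pos}, the points of $F$ are $C^{-j}$-separated. Lemma~\ref{l.dilation} gives $t$ with $0<|t|\leqslant\delta^{-C}$ such that $tF+\cL$ is $\delta/2$-dense.

Take $J=O(\log(1/\delta))$ so large that $\delta^{-C}\theta^J\leqslant\delta^2$. If $K$ is large and $|s|\leqslant1/N$, then $|s_{0^J}(Z)e^{\Xi_J}|\geqslant|st|$. Let $v$ be the longest prefix of $\bx$ such that $|s_{v0^J}(Z)e^{\Xi_J}|\geqslant|st|$. By Lemma~\ref{l.states}, the two sides have bounded ratio. Hence
\[
|s_v(Z)|\leqslant e^{CJ^2}|st|\leqslant N|s|.
\]

Lemma~\ref{l.scales} gives a word $w$ ending with $0^J$ such that $s_{v0^Jw}(Z)=st(1+O(\theta^J))$. The state $Z_{v0^Jw}$ is $O(\theta^J)$-close to $Z_*$. By \eqref{e.pos}, the numbers
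\[
s^{-1}\pos(Z,\,v\,0^J\,w\,u\,0^\infty),\qquad u\in\{0,1\}^j,
\]
form a translate of $tF$ up to errors $O(\delta^2)$. They are therefore $\delta$-dense modulo $\cL$, and one of these sequences is the required $\tilde\bx$.\qed

\section{Proof of Theorem~\ref{t.main}: robust tangencies and sinks}\label{s.robust}

\subsection{Choice of the parameter}

Apply Propositions~\ref{p.embed} and~\ref{p.thin} with $c_0=i$. We get $\mu_1$, arbitrarily close to $0$, at which the saddle $Q\in\Gamma$ is homoclinically related to $P$ and has a simple tangency. This fixes $K$. Take $R$ large, and put $\delta=(\log R)^{-3}$. Then
\[
N=\exp\big(9K(\log\log R)^2\big)\leqslant R^{1/5}.
\]

Consider the branches $g_i$ of Proposition~\ref{p.grids}. By item (2) with $\xi=0$, one of them, $g_\alpha$, satisfies $g_\alpha(0)=O(1/R)$. We apply the renormalisation scheme to the tangency of $Q$, and Proposition~\ref{p.embed} to $c_R$ and the fixed point of $g_\alpha$.

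We get $\mu_2$, arbitrarily close to $\mu_1$, at which the $g_i$ define a horseshoe $\Gamma'$ through \eqref{e.branch}. We may assume that, for all horizontal discs,
\begin{equation}\label{e.close}
\|G_i-(g_i(\xi_1),0)\|_{C^1}\leqslant R^{-2}.
\end{equation}
We discard the branches not used in Proposition~\ref{p.grids}(2). The remaining ones satisfy $|g_i'(0)|\geqslant1/(CR\log^2R)$, so $\Gamma'$ is aligned for $f$. Its saddle $Q'$ with itinerary $\alpha$ is homoclinically related to $Q$, and has a quadratic tangency with nonzero speed.

By the inclination lemma, the unstable manifold of the orbit of $Q$ accumulates on that of $Q'$, uniformly in $\mu$. By Hurwitz's theorem there is $\mu_3$, arbitrarily close to $\mu_2$, at which it has a quadratic tangency with $W^s(Q')$. The speed is again nonzero.

Put $f=f_{\mu_3}$, and apply Proposition~\ref{p.gap} with $\varepsilon=R^{-2}$. This gives $m$ and a neighbourhood of $f$.

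\subsection{The superposition region}

Let $\bx$ be a sequence beginning with $0^m$, and let $w$ be a word beginning with $\alpha^m$. Put $S'_w=S's_w(Z')$ and
\[
\rho_g(\bx,w)=\frac{\Delta_g(\bx,w\alpha^\infty)}{S'_w}+\pos(Z'_w,\alpha^\infty).
\]
This number is the position of the fold of the leaf $\bx$, seen in the piece $w$. We say that $(\bx,w)$ is \emph{in superposition} if $|\rho_g(\bx,w)|<1/10$.

\begin{prop}\label{p.superposition}
There is $m'\geqslant m$ such that the following holds for all $g$ near $f$. If $(\bx,w)$ is in superposition and $|w|\geqslant m'$, then some pair $(\tilde\bx,wi)$ is in superposition.
\end{prop}

\begin{proof}
Let $\ell$ be the function of the state $Z'_w$. Since $|\partial_1\ell-1|<1/2$, there is $|\xi|\leqslant1/5$ with $\ell(\xi e_1)=\rho_g(\bx,w)$. Let $\tau,t_0$ be given by Proposition~\ref{p.grids}(2) at $\xi$, and put
\[
s=\frac{S'_w}S\,\tau\,\partial_1\ell(\xi e_1).
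\]

If $m'$ is large, $s$ is as small as we wish. Proposition~\ref{p.thin} then gives $\tilde\bx$, a common prefix $v$ with $|s_v|\leqslant N|s|$, and $\omega\in t_0+\cL$ such that
\begin{equation}\label{e.hit}
|\pos(Z,\tilde\bx)-\pos(Z,\bx)-s\omega|\leqslant\delta|s|.
\end{equation}
Since $|s_v|\geqslant C^{-|v|}$, the word $v$ is long, so it begins with $0^m$. By \eqref{e.pos}, $|\omega|\leqslant2N+1\leqslant R^{1/4}$.

Let $i$ be the branch that Proposition~\ref{p.grids}(2) assigns to $\omega$. In the rest of the proof, constants do not depend on $R$. By \eqref{e.close} and Taylor's formula,
\begin{equation}\label{e.taylor}
\ell(G_i(0))=\ell(\xi e_1)+\partial_1\ell(\xi e_1)\,\tau\omega+O(R^{-1/2}|\tau|).
\end{equation}

We have $|Ss_v|\leqslant N|Ss|\leqslant|S'_w|$. So Proposition~\ref{p.gap} and \eqref{e.pos} give
\begin{multline*}
S'_{wi}\,\rho_g(\tilde\bx,wi)=S'_w\big[\rho_g(\bx,w)-\ell(G_i(0))\big]\\
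+S\big[\pos(Z,\tilde\bx)-\pos(Z,\bx)\big]+O(R^{-2}|S'_w|).
\end{multline*}
By \eqref{e.hit} and \eqref{e.taylor}, the terms in $\omega$ cancel, and the right side is $O\big((\delta+R^{-1/2})|\tau S'_w|\big)$.

On the other hand, Lemma~\ref{l.states} gives $|S'_{wi}|\geqslant|\tau S'_w|/(C\log^2R)$. Therefore
\[
|\rho_g(\tilde\bx,wi)|\leqslant C(\delta+R^{-1/2})\log^2R<1/10
\]
for $R$ large.
\end{proof}

\subsection{Robust tangencies}

Since $\Delta_f(0^\infty,\alpha^\infty)=0$, we have
\[
\rho_f(0^\infty,\alpha^{m'})=\pos(Z'_{\alpha^{m'}},\alpha^\infty)=O(1/R).
\]
Hence $(0^\infty,\alpha^{m'})$ is in superposition for every $g$ near $f$. Proposition~\ref{p.superposition} then gives pairs $(\bx_j,w_j)$ in superposition with $|w_j|\to\infty$. For these pairs,
\[
|\Delta_g(\bx_j,w_j\alpha^\infty)|\leqslant2|S'_{w_j}|\longrightarrow0.
\]
By compactness $\Delta_g$ has a zero. So $W^u(\Gamma_g)$ and $W^s(\Gamma'_g)$ are tangent.

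The sets $\{P\}$, $\Gamma$, and $\Gamma'$ are homoclinically related. By shadowing, they lie in a single transitive hyperbolic set, and we have shown that this set has a robust tangency. Let $\mathcal N$ be the union of small discs about the parameters $\mu_3$ obtained in this way. This proves Theorem~\ref{t.main}(i).

\subsection{Sinks}

Let $d_u=1$ and $\mu\in\mathcal N$. The tangent leaves found above are close to the two leaves that are tangent at $\mu_3$, uniformly in the parameter. If $m$ is large and the discs are small, their tangency is therefore quadratic and has nonzero speed.

These leaves are limits of pieces of $W^u(P)$ and $W^s(P)$, again uniformly in the parameter. By Hurwitz's theorem, $P$ has a simple tangency at parameters arbitrarily close to $\mu$. At such a tangency, \eqref{e.ren} with $c=0$ gives sinks of arbitrarily large period.

Hence, for each $k$, the parameters having a sink of period greater than $k$ form an open and dense subset of $\mathcal N$. Intersecting these sets proves Theorem~\ref{t.main}(ii).\qed

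\section{Calculations in the renormalisation scheme}\label{s.calc}

We prove Proposition~\ref{p.ren}. No linearisation at $P$ is assumed.

\subsection{The passage near the saddle}

Take coordinates $(x,y)\in\C^{d_u}\times\C^{d_s}$ on a small box about $P$, holomorphic in $\mu$, with $W^u_{\rm loc}=\{y=0\}$ and $W^s_{\rm loc}=\{x=0\}$. For each $(x,y)$ there is a unique orbit segment $(x_j,y_j)_{0\leqslant j\leqslant n}$ in the box with $y_0=y$ and $x_n=x$. Write $x_0=A_n(x,y)$ and $y_n=B_n(x,y)$.

\begin{lemma}\label{l.passage}
Uniformly in $(x,y,\mu)$,
\[
\sigma^nA_n(x,y)\to k^u(x)\,\mathbf n^u(y),\qquad\lambda^{-n}B_n(x,y)\to k^s(y)\,\mathbf n^s(x).
\]
Here $k^u$ is a holomorphic function with zero set $W^{uu}_{\rm loc}$, and $\mathbf n^u$ is a nonvanishing vector field. Along the homoclinic orbit, $\ker dk^u=E^{uu}$, and $\mathbf n^u$ spans $(E^{ss}\oplus E^c)/TW^s$. The symmetric statements hold for $k^s$ and $\mathbf n^s$.
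\end{lemma}

\begin{proof}
Since $\{x=0\}$ is invariant, $x_j=M(x_{j+1},y_j)\,x_{j+1}$ for a holomorphic matrix $M$. Along the segment, $M=M(0,0)+O(\theta^j+\theta^{n-j})$ with $\theta<1$. By \textbf{(A)}, the powers of $\sigma M(0,0)$ converge to a projection of rank one. So all products of consecutive factors $\sigma M$ are bounded.

Split the full product into its first $k$ factors, its last $k$ factors, and the middle. As $n\to\infty$, the outer parts converge to the products along the forward orbit of $(0,y)$ and along the backward orbit of $(x,0)$. The middle is within $O(\theta^k)+o(1)$ of the projection. Letting $k\to\infty$ gives the limit and its product form.

By construction, $k^u\circ f=\sigma k^u$ and $dk^u(0)\ne0$. Also $Df\,\mathbf n^u=\sigma\,\mathbf n^u\circ f$ modulo $TW^s$, and $\mathbf n^u(0)\ne0$. The remaining assertions follow by comparing growth rates.
\end{proof}

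\subsection{The transition}

Let $f^{n_0}\colon(x,y)\mapsto(\bar x,\bar y)$ send a point $(x^*,0)$ of the orbit of tangency to a point $(0,y^*)$. Choose linear coordinates $\bar x=(\bar x_1,v)$ such that $d\bar x_1$ vanishes on $TW^u$ at $(0,y^*)$.

By \textbf{(C)} and the Morse lemma with parameters, there is a function $t$ such that $(t,v,y)$ are coordinates near $(x^*,0)$ and
\[
\bar x_1=t^2+\phi(v,y),\qquad x=\mathcal X(t,v,y),\qquad\bar y=\mathcal Y(t,v,y).
\]
After a change of parameter, $\phi(0,0)=\mu$. At $\mu=0$ we have $\partial_v\phi(0,0)=0$, and $\partial_t$ spans the line $L$ of \eqref{e.line}. By \textbf{(B)}, \eqref{e.line}, and Lemma~\ref{l.passage}, the following five numbers are nonzero at the tangency:
\begin{equation}\label{e.nonzero}
k^u(x^*),\quad dk^u(\partial_t\mathcal X),\quad dk^s(\partial_t\mathcal Y),\quad d\bar x_1(\mathbf n^u),\quad\partial_y\phi(\mathbf n^s).
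\end{equation}
We choose linear coordinates in $\C^{d_s}$ such that $\partial_t\mathcal Y=e_1$ and $dk^s(y^*)$ is a multiple of the first coordinate.

\subsection{The return map}

Consider the points $(x_0,\eta)$ whose $n$-th iterate $(x,y)$ is near $(x^*,0)$. They are parametrised by $(t,v,\eta)$: solving $x=\mathcal X(t,v,y)$ and $y=B_n(x,\eta)$ gives
\[
x=\mathcal X(t,v,0)+O(\lambda^n),\qquad y=O(\lambda^n),\qquad\partial_\eta y=\lambda^n\big(\mathbf n^s\otimes dk^s+o(1)\big).
\]
The map $f^{n+n_0}$ sends $(t,v,\eta)$ to $(\bar t,\bar v,\bar\eta)$ if and only if
\[
\bar\eta=\mathcal Y(t,v,y),\qquad\big(t^2+\phi(v,y),\,v\big)=A_n\big(x(\bar t,\bar v,\bar\eta),\bar\eta\big).
\]

We solve for $(v,\bar\eta)$ by the contraction principle. Since $|\lambda\sigma|<1$, the system becomes
\begin{equation}\label{e.system}
t^2+\mu=\sigma^{-n}\mathcal H_n,\qquad v=\sigma^{-n}\mathcal V_n,\qquad\bar\eta=\mathcal Y(t,0,0)+\sigma^{-n}\mathcal Y_n.
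\end{equation}
Here $\mathcal H_n,\mathcal V_n,\mathcal Y_n$ are uniformly bounded holomorphic functions of $(t,\eta,\bar t,\bar v,\mu)$ on a fixed domain, in which $\eta$ ranges over the whole local stable manifold. As $n\to\infty$ and $\mu\to0$,
\begin{equation}\label{e.limits}
\begin{gathered}
\mathcal H_n\to d\bar x_1\big(\mathbf n^u(\mathcal Y(t,0,0))\big)\,k^u(\mathcal X(\bar t,\bar v,0)),\\
\partial_\eta\mathcal H_n=-(\lambda\sigma)^n\big(\partial_y\phi(\mathbf n^s)\,dk^s+o(1)\big),\\
\partial_\eta\mathcal V_n=O(\lambda^n),\qquad\partial_\eta\bar\eta=O(\lambda^n).
\end{gathered}
\end{equation}

\subsection{Rescaling}

Set $(\bar t,\bar v,\bar\eta)=(t,v,\eta)$, and let $(t_n,v_n,\eta_n)$ solve the last two equations of \eqref{e.system} together with $2t=\sigma^{-n}\partial_t\mathcal H_n$. Let $\mathcal H_n^0$ and $h_n$ be the values of $\mathcal H_n$ and $\partial_{\bar t}\mathcal H_n$ at this point. By \eqref{e.nonzero} and \eqref{e.limits}, both have nonzero limits. Define
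\begin{gather*}
t=t_n+h_n\sigma^{-n}X,\qquad v=v_n+r_n^{-3}V,\qquad\eta=\eta_n+h_n\sigma^{-n}Y,\\
c=h_n^{-2}\sigma^{2n}\big(\mu+t_n^2-\sigma^{-n}\mathcal H_n^0\big),
\end{gather*}
where $r_n$ is evaluated at $\mu=0$. The function $c$ vanishes at some $\mu$ with $|\mu|\asymp|\sigma|^{-n}$. It is asymptotically affine on discs of radius $O(|\sigma|^{-2n})$ about that point. Its inverse is $\mu_n(c)$.

We expand \eqref{e.system} at $Y=0$, in the range $\varrho=O(r_n)$. The choice of $t_n$ removes the term linear in $X$ from the first equation. We obtain \eqref{e.ren} with
\[
\epsilon_1=O(\varrho/r_n),\qquad\epsilon_2=O(\varrho/r_n),\qquad\epsilon_3=o(\varrho).
\]
The derivatives in \eqref{e.limits} then give item (1), with $b_n$ a nonzero constant times $(\lambda\sigma)^n$.

Replacing $\eta_n$ by an arbitrary $\eta$ changes $\mathcal H_n$ by a function that is $O(b_n)$ together with its derivatives. After rescaling, this adds to $\epsilon_1$ a function that vanishes at $Y=0$ and has derivatives $O(b_n)$. Let $\vartheta(Y^0)$ be its value at $Y=Y^0$, $X=\bar X=0$, $\bar V=0$. The corresponding changes in $\epsilon_2$ and $\epsilon_3$ are $O(b_n/r_n)$ and $O(b_n)$. This proves item (2).

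For item (3), the disc $\{\eta=0\}$ lies in $W^u(P)$. The set $\{v=0,\ t^2=-\phi(0,y)\}$ lies in $W^s(P)$. On it, $t^2=-\mu+O(\lambda^n)$ with $|\mu|\asymp|\sigma|^{-n}$, so either square root gives the required graph.\qed

\end{document}
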